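\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, a4wide, hyperref}

\newtheorem{question}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\spin}{\mathfrak{s}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\curv}{\mathrm{curv}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Ricci curvature, diameter and the Seiberg--Witten invariants of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed four-manifold with Ricci curvature bounded below and diameter bounded above can have arbitrarily small volume and arbitrarily large second Betti number. We show that, when $b_1=0$, these two bounds nevertheless control the Seiberg--Witten invariants, and leave only finitely many possibilities for them in each homeomorphism type. It follows that the topological $K3$ surface has smooth structures on which every metric with $\Ric\geq-3$ has diameter larger than any prescribed number, and that only finitely many simply connected minimal complex surfaces, up to diffeomorphism, carry a Riemannian metric satisfying given bounds. The main step is a spectral gap for coexact $1$-forms which holds without any assumption on the volume.
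\end{abstract}

\maketitle

\section*{Introduction}
By a theorem of Gromov \cite{Gro}, the Betti numbers of a closed manifold are bounded in terms of its dimension, its diameter and a lower bound on its sectional curvature. Far fewer invariants are known to be controlled when only the Ricci curvature is bounded below. They include the first Betti number and the $\hat{A}$-genus of a spin manifold, by work of Gromov and Gallot (see \cite{Ber}), and the number of generators of the fundamental group \cite{KW}. The second Betti number is not controlled, already in dimension four \cite{SY}, and not even if the volume is bounded below \cite{Per}.

In dimension four there is a further issue, because a single closed topological manifold can carry infinitely many smooth structures. To compare these geometrically, define the \textit{Ricci diameter} of a closed smooth four-manifold $X$ as
\begin{equation*}
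\rd(X)=\inf\{\mathrm{diam}(X,g)\ :\ \Ric_g\geq-3\}.
\end{equation*}
It vanishes exactly when $X$ has almost nonnegative Ricci curvature.

\begin{question}\label{q1}
Given a closed topological four-manifold and $D>0$, do only finitely many of its smooth structures have $\rd<D$?
\end{question}

Finiteness of diffeomorphism types is known if one adds a lower bound on the volume together with a second curvature hypothesis: an upper bound on the Ricci curvature (Cheeger--Naber \cite{CN}), a lower bound on the sectional curvature (Pro--Wilhelm \cite{PW}), or an $L^2$ bound on the curvature tensor (Jiang--Wei \cite{JW}). Without such hypotheses, as far as we know even the following was open.

\begin{question}\label{q2}
Is there a closed topological manifold on whose smooth structures $\rd$ is \textbf{unbounded}?
\end{question}

The usual curvature estimates of Seiberg--Witten theory do not decide this. For each metric they confine the basic classes to an ellipsoid in $H^2(X;\mathbb{R})$ \cite{Wit}, but the shape of the ellipsoid depends on the metric. They also give a lower bound on the volume, hence on $\rd$, when a basic class has positive square. This is of no use for the elliptic surfaces homeomorphic to $K3$, all of which collapse with bounded Ricci curvature \cite{LeB}. Bounds on Ricci curvature, diameter and volume were used by Ruberman \cite{Rub} to show that the invariants vanish if the scalar curvature is positive outside a set of small volume.

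In this paper we answer Question \ref{q2} in the affirmative, and we answer Question \ref{q1} to the extent that smooth structures are distinguished by their Seiberg--Witten invariants. All four-manifolds will be closed, connected, oriented and smooth.

\begin{defn}
We call $X$ \textit{admissible} if either $b_1(X)=0$ and $b^+(X)\geq2$, or $H_1(X;\Z)=0$, $b^+(X)=1$ and $b^-(X)\leq9$. We then write $\SW(X,\spin)\in\Z$ for the Seiberg--Witten invariant of a spin$^c$ structure $\spin$, computed with a small perturbation; it does not depend on the metric (see \cite{Sza} for the second case). The \textit{Seiberg--Witten type} of $X$ is the isomorphism class of the lattice $\Gamma=H^2(X;\Z)/\mathrm{torsion}$, with its intersection form and with the function
\begin{equation*}
\Gamma\to\Z,\qquad \kappa\mapsto\sum_{c_1(\spin)=\kappa}\SW(X,\spin),
\end{equation*}
the latter being considered up to an overall sign.
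\end{defn}

Our main results are the following.

\begin{thm}\label{boundthm}
For every $D>0$ there is a constant $N(D)$ with the following property. If $X$ is admissible, $\rd(X)<D$, and the Seiberg--Witten invariants of $X$ are not all zero, then
\begin{equation*}
b^+(X)\leq N(D),\qquad |H_1(X;\Z)|\leq N(D),\qquad |\SW(X,\spin)|\leq N(D)\ \text{ for all }\spin.
\end{equation*}
\end{thm}

\begin{thm}\label{finitethm}
For every $D,b>0$, the manifolds as in Theorem \ref{boundthm} with $b^-\leq b$ fall into \textbf{finitely many} Seiberg--Witten types.
\end{thm}

Neither statement involves a lower bound on the volume or an upper bound on any curvature. The second one has an immediate consequence.

\begin{cor}\label{exotic}
If $X_1,X_2,\dots$ are smooth structures on the same oriented topological manifold which are admissible and have pairwise distinct Seiberg--Witten types, then $\rd(X_i)\to\infty$.
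\end{cor}

This applies, for instance, to the Fintushel--Stern knot surgeries on $K3$ \cite{FS} along any sequence of knots with distinct Alexander polynomials, and to the Dolgachev surfaces, which are homeomorphic to $\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2$. In both cases the standard smooth structure has $\rd=0$, since it has a metric of zero, respectively positive \cite{SY}, Ricci curvature. In the next two classes of manifolds there is no need to fix the topology.

\begin{cor}\label{surfaces}
Let $D>0$.
\begin{enumerate}
\item Minimal symplectic four-manifolds with $b_1=0$, $b^+\geq2$ and $\rd<D$ fall into finitely many Seiberg--Witten types.
\item Simply connected minimal compact complex surfaces with $\rd<D$ fall into finitely many diffeomorphism types.
\end{enumerate}
\end{cor}

\begin{remark}
The metrics here are not assumed to be related to the symplectic or complex structure. Question \ref{q1} itself remains open: our methods say nothing about smooth structures with the same Seiberg--Witten invariants.
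\end{remark}

To control a solution of the Seiberg--Witten equations one has to recover a connection from its curvature, and this requires a lower bound for the first eigenvalue $\lambda_1^*$ of the Hodge Laplacian on coexact $1$-forms. Honda and Mondino \cite{HM} proved such a bound for four-manifolds with bounded diameter, two-sided bounds on the Ricci curvature and volume bounded below. When the volume collapses, $\lambda_1^*$ can tend to zero even if the sectional curvature and the diameter stay bounded \cite{CC}. We show that this cannot happen in the presence of a Dirac operator of positive index.

\begin{thm}\label{gapthm}
For all $D,\Lambda>0$ there is $\delta>0$ with the following property. Let $(X,g)$ have $\Ric\geq-3$ and diameter at most $D$. Suppose that it carries a spin$^c$ connection $A$ whose Dirac operator has positive index, and such that $|F^+_{A^t}|\leq\Lambda$ everywhere, where $A^t$ is the induced connection on the determinant line. Then $\lambda_1^*(X,g)\geq\delta$.
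\end{thm}

In particular, spin four-manifolds of non-zero signature have a gap which depends only on $D$.

\vspace{0.3cm}

\textbf{Strategy of the proof. }The argument has two parts.
\begin{enumerate}
\item A small coexact eigenvalue, or an integral class with a small harmonic representative, gives a line bundle $L$ with small curvature. By the index theorem, each of the twists by $L,L^2,\dots,L^K$ has a harmonic spinor, where $K$ is very large. This forces the horizontal heat flow on the circle bundle of $L$ to keep, at time one, a definite amount of mass on short arcs of the fibers. An integrated Li--Yau inequality shows that this concentration persists for a long time. We deduce that a bounded power of $L$ is close to the trivial connection, which is a contradiction.
\item Given the gap, we estimate solutions by means of the Sobolev constant and $\lambda_1^*$, and show that only the eigenvalues of the Dirac operator in a bounded window matter. This technique was used by Lin \cite{Lin} to bound Floer gradings on hyperbolic three-manifolds, with a lower bound on $\lambda_1^*$ as a hypothesis. Combined with a finite-dimensional approximation in the manner of Furuta \cite{Fur}, it expresses $\SW(X,\spin)$ as a count of zeros of a polynomial map of bounded degree in a bounded number of variables.
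\end{enumerate}

\vspace{0.3cm}

\textbf{Structure of the paper. }Section \ref{background} fixes notation for the Seiberg--Witten equations, and Section \ref{analysis} collects the analytic consequences of the bounds on Ricci curvature and diameter. Part (1) occupies Sections \ref{linebundles}, \ref{heat} and \ref{gap}, and part (2) is carried out in Section \ref{count}. In Section \ref{conclusion} we count the basic classes and deduce the main results.

\vspace{0.5cm}
\section{Preliminaries on the Seiberg--Witten equations}\label{background}

We write $\M(D)$ for the class of Riemannian four-manifolds with $\Ric\geq-3$ and diameter at most $D$, and from now on $(X,g)\in\M(D)$. The letter $C$ stands for a positive constant which depends only on $D$ unless stated otherwise, and may change from line to line. \textit{Integrals and the norms $\|\cdot\|_p$ are taken with respect to the Riemannian measure normalized to have total mass one.}
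\\
\par
\textit{The equations.} We follow the conventions of \cite{KM}. Let $\spin$ be a spin$^c$ structure, with spinor bundles $S^{\pm}$ and Clifford multiplication $\rho$. Let $\mathfrak{h}$ be the bundle of traceless Hermitian endomorphisms of $S^+$, with the Hilbert--Schmidt norm; $\rho:i\Lambda^+\to\mathfrak{h}$ is a constant multiple of an isometry. For a spin$^c$ connection $A$ and $\Phi\in\Gamma(S^+)$ put
\begin{equation*}
\Rc_A=\tfrac12\rho(F^+_{A^t}),\qquad q(\Phi)=(\Phi\Phi^*)_0.
\end{equation*}
Then $\Rc_{A+a}=\Rc_A+\rho(d^+a)$ for $a\in i\Omega^1$, while $|q(\Phi)|=|\Phi|^2/\sqrt2$ and $\langle q(\Phi)\Phi,\Phi\rangle=|\Phi|^4/2$. The Dirac operator $\Dir_A:\Gamma(S^+)\to\Gamma(S^-)$ has complex index $\ind(\spin)=(c_1(\spin)^2-\sigma(X))/8$, and satisfies
\begin{equation}\label{weitz}
\Dir_A^*\Dir_A=\nabla_A^*\nabla_A+\frac{\mathrm{scal}}{4}+\Rc_A,\qquad\text{where }\ \frac{\mathrm{scal}}{4}\geq-3.
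\end{equation}

For the rest of this section $X$ is admissible. Fix a small generic smooth $\eta\in\Gamma(\mathfrak{h})$ with $|\eta|\leq1$. The equations
\begin{equation}\label{sweq}
\Rc_A=q(\Phi)+\eta,\qquad \Dir_A\Phi=0
\end{equation}
have no solution with $\Phi=0$, and their moduli space is a closed manifold of dimension
\begin{equation}\label{dimension}
d(\spin)=2\,\ind(\spin)-1-b^+=\tfrac14\left(c_1(\spin)^2-4-5b^++b^-\right).
\end{equation}
The invariant $\SW(X,\spin)$ is the integral over it of the top power of the Chern class of the based moduli space, and is zero if $d(\spin)$ is odd or negative.

At a maximum point of $|\Phi|$, equations (\ref{weitz}) and (\ref{sweq}) give $|\Phi|^2/2\leq4$. Hence every solution satisfies
\begin{equation}\label{pointwise}
|\Phi|^2\leq8,\qquad |q(\Phi)|\leq6,\qquad |\Rc_A|\leq7.
\end{equation}
If $\SW(X,\spin)\neq0$ then a smooth solution exists, and $\ind(\spin)>0$ by (\ref{dimension}).
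\\
\par
\textit{Equivariant counts.} The definition of the invariant applies in the following generality (compare \cite{BF}). Let $l:W\to W'$ be a complex linear Fredholm operator between Sobolev spaces, or between finite-dimensional spaces. Let $H$ be an oriented finite-dimensional real vector space with trivial circle action, and put $d=2\,\ind(l)-1-\dim H$. Consider a smooth $S^1$-equivariant map $\mathcal{F}:W\to W'\oplus H$ whose derivatives differ from $(l,0)$ by compact operators. Let $\mathcal{O}\subset W$ be an invariant open set such that $\mathcal{F}^{-1}(0)\cap\mathcal{O}$ is compact and does not contain the origin. After a small equivariant perturbation this zero set is a circle bundle over a closed oriented $d$-manifold, and integrating the top power of its Chern class gives an integer $\#(\mathcal{F},\mathcal{O})$. This integer does not change under homotopies of such maps whose total zero set in $\mathcal{O}\times[0,1]$ is compact and avoids the origin. Up to sign, it does not change when one takes the product of $\mathcal{F}$ with an equivariant linear isomorphism.
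\\
\par
\textit{Elimination of the connection.} Suppose $\SW(X,\spin)\neq0$. Fix a smooth solution $(A_0,\Phi_0)$ and put $\Dir=\Dir_{A_0}$ and $\xi_0=q(\Phi_0)$. Let $H\subset\Gamma(\mathfrak{h})$ correspond to the harmonic self-dual forms, and let $\Pi$ be the orthogonal projection onto $H$. For $\xi\in\Gamma(\mathfrak{h})$, let $G\xi$ be the unique coexact imaginary $1$-form with $\rho(d^+G\xi)=\xi-\Pi\xi$.

As $b_1=0$, we can write $A=A_0+a$ with $a$ coexact, and only the constant gauge transformations remain. The first equation in (\ref{sweq}) becomes $\rho(d^+a)=q(\Phi)-\xi_0$. Its component orthogonal to $H$ is solved, uniquely and transversally, by $a=G(q(\Phi)-\xi_0)$. Therefore $\SW(X,\spin)=\pm\#(\mathcal{F},L^8_1(S^+))$, where
\begin{equation}\label{reduced}
\mathcal{F}:L^8_1(S^+)\to L^8(S^-)\oplus H,\qquad \mathcal{F}(\Phi)=\Big(\Dir\Phi+\rho\big(G(q(\Phi)-\xi_0)\big)\Phi,\ \Pi(q(\Phi)-\xi_0)\Big).
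\end{equation}
Here $L^8_1$ is the space of sections with one derivative in $L^8$; it embeds compactly in $C^0$. The absence of reducible solutions means that $\Pi\xi_0\neq0$.

\vspace{0.5cm}
\section{Sobolev inequalities and heat kernels}\label{analysis}

The material in this section is standard; see \cite{Ber} for a survey. It is the normalization of the measure that makes the constants independent of the volume.

By Bishop's inequality, $\vol(X)\leq C$. Gallot's isoperimetric inequality \cite{Gal} states that a domain $\Omega$ with at most half of the total volume satisfies
\begin{equation*}
\left(\frac{\vol(\Omega)}{\vol(X)}\right)^{3/4}\leq C\,\frac{\mathrm{area}(\partial\Omega)}{\vol(X)}.
\end{equation*}
By the coarea formula it implies, for all Lipschitz functions $f$, the Sobolev and Morrey inequalities
\begin{align}
\|f\|_4^2&\leq C\left(\|df\|_2^2+\|f\|_2^2\right),\label{sobolev}\\
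\max f-\min f&\leq C\|df\|_8.\label{morrey}
\end{align}
By Kato's inequality, (\ref{sobolev}) holds with the same constant for sections of any bundle with a metric connection.

On any closed four-manifold with $\Ric\geq-3$, the heat kernel of the unnormalized measure is bounded on the diagonal, at a time $t\leq1$, by a universal multiple of $1/\vol B(x,\sqrt t)$ \cite{LY}. Together with the Bishop--Gromov inequality, this shows that the heat kernel $p_t$ of the normalized measure of $X$ satisfies
\begin{equation}\label{heatbound}
p_t(x,y)\leq C_1\qquad\text{for all }x,y\text{ and all }t\geq1/4,
\end{equation}
where $C_1=C_1(D)\geq1$ is fixed once and for all.

Finally we need the domination theorem of \cite{HSU}. On a Hermitian bundle with a unitary connection over a closed Riemannian manifold, let $\mathcal{V}\geq-\Lambda$ be a Hermitian endomorphism. Then the kernel of $e^{-t(\nabla^*\nabla+\mathcal{V})}$ is bounded pointwise, in operator norm, by $e^{\Lambda t}$ times the scalar heat kernel.

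\begin{lemma}\label{weyl}
Consider an operator $\mathcal{L}=\nabla^*\nabla+\mathcal{V}$ with $\mathcal{V}\geq-\Lambda$ on a bundle of rank $r$ over $X$, and let $U$ be the sum of its eigenspaces with eigenvalue at most $\mu$. Then
\begin{equation*}
\dim U\leq rC_1e^{\Lambda+\mu},\qquad \|u\|_\infty\leq C_1e^{\Lambda+\mu}\|u\|_2\ \text{ for all }u\in U.
\end{equation*}
\end{lemma}
\begin{proof}
The kernel of $e^{-\mathcal{L}}$ is bounded by $C_1e^{\Lambda}$. Taking the trace gives the first claim. For the second, write $u=e^{-\mathcal{L}}v$ with $\|v\|_2\leq e^\mu\|u\|_2$.
\end{proof}

\begin{lemma}\label{moser}
If a coclosed $1$-form $a$ and a $2$-form $\zeta$ satisfy $d^*da=d^*\zeta$, then $\|a\|_\infty\leq C(\|\zeta\|_\infty+\|a\|_2)$.
\end{lemma}
\begin{proof}
Rescale so that $\|\zeta\|_\infty+\|a\|_2\leq1$, and put $v=(1+|a|^2)^{1/2}$. Pairing the equation $\nabla^*\nabla a+\Ric(a)=d^*\zeta$ with $v^{2p-2}a$, where $p\geq1$, we get
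\begin{equation*}
\int v^{2p-2}|\nabla a|^2\leq3\int v^{2p}+Cp\int v^{2p-2}|\nabla a|.
\end{equation*}
By Cauchy--Schwarz the left hand side is at most $Cp^2\int v^{2p}$. Since $|dv|\leq|\nabla a|$, applying (\ref{sobolev}) to $v^p$ gives $\|v\|_{4p}\leq(Cp^4)^{1/2p}\|v\|_{2p}$. Iterating with $p=1,2,4,\dots$ we obtain $\|v\|_\infty\leq C\|v\|_2\leq C$.
\end{proof}

\vspace{0.5cm}
\section{An estimate for line bundles of small curvature}\label{linebundles}

From now on all bundles are Hermitian and come with a unitary connection. We write $\lambda(E)$ for the lowest eigenvalue of $\nabla^*\nabla$ on a bundle $E$. For a line bundle $L$ with curvature $i\omega$ we put
\begin{equation*}
\curv(L)=\|\omega\|_2+\|d^*\omega\|_\infty,
\end{equation*}
so that $\curv(L^k)=|k|\,\curv(L)$. A pointwise bound on $\omega$ will not be available, because the Bochner formula on $2$-forms involves the Weyl tensor.

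Let $P\to X$ be the principal circle bundle of $L$, with its invariant probability measure lying over that of $X$, and let $T$ be the generator of the circle action. Sections of $L^k$ are the functions $h$ on $P$ with $Th=ikh$. For any function $h$ on $P$, let $\nabla h$ be its horizontal derivative, which is a section of the pullback of $T^*X$. Let $\Delta=-\nabla^*\nabla$ be the horizontal Laplacian. On sections of $L^k$ these are the covariant derivative and minus the connection Laplacian.

Horizontal derivatives commute with $T$, and the commutator of $\nabla_i$ and $\nabla_j$ is the sum of the Riemann curvature term and $\omega_{ij}T$. Commuting twice in $\nabla_i\nabla_i\nabla_jh$ gives the horizontal Bochner formula (compare \cite{BG})
\begin{equation}\label{bochner}
\Delta\nabla h=\nabla\Delta h+\Ric(\nabla h)+2\,\omega(\nabla Th,\cdot)-(Th)\,d^*\omega.
\end{equation}

\begin{lemma}\label{l4}
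There is $\varepsilon_0=\varepsilon_0(D)>0$ such that, if $\curv(L)\leq\varepsilon_0$, every smooth section $u$ of $L$ satisfies
\begin{equation*}
\|\nabla u\|_4^2\leq C\left(\|\Delta u\|_2^2+\|\nabla u\|_2^2+\curv(L)^2\|u\|_2^2\right).
\end{equation*}
\end{lemma}
\begin{proof}
Pair (\ref{bochner}), for $h=u$, with $\nabla u$ and integrate. This gives
\begin{equation*}
\|\nabla\nabla u\|_2^2\leq\|\Delta u\|_2^2+3\|\nabla u\|_2^2+2\|\omega\|_2\|\nabla u\|_4^2+\|d^*\omega\|_\infty\|u\|_2\|\nabla u\|_2.
\end{equation*}
Insert this in (\ref{sobolev}) applied to $\nabla u$. If $\varepsilon_0$ is small, the third term can be absorbed.
\end{proof}

\begin{prop}\label{trivial}
There is $\varepsilon_1=\varepsilon_1(D)>0$ such that, if $\curv(L)\leq\varepsilon_1$ and $\lambda(L)\leq\varepsilon_1$, then $L$ has a smooth section $\mathbf{e}$ with $|\mathbf{e}|=1$ everywhere and $\|\nabla\mathbf{e}\|_2\leq1$. In particular $L$ is topologically trivial.
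\end{prop}
\begin{proof}
Take $\varepsilon_1\leq\min(1,\varepsilon_0)$. Let $u$ be a lowest eigensection with $\|u\|_2=1$, and put $w=\nabla u$. Then $\|u\|_\infty\leq C$ by Lemma \ref{weyl}, and $\|w\|_4^2\leq C\varepsilon_1$ by Lemma \ref{l4}. Put $y=|w|^2$, so that
\begin{equation*}
\mathrm{Re}\langle\nabla w,\nabla(yw)\rangle=y|\nabla w|^2+\tfrac12|dy|^2.
\end{equation*}
Pairing (\ref{bochner}) with $yw$ therefore gives
\begin{equation*}
\tfrac12\|dy\|_2^2\leq4\|w\|_4^4+2\varepsilon_1\|y\|_4^2+C\varepsilon_1\|w\|_4^3.
\end{equation*}
We apply (\ref{sobolev}) to $y$ and, for small $\varepsilon_1$, absorb the middle term. The result is $\|w\|_8^4=\|y\|_4^2\leq C\varepsilon_1^2$. By (\ref{morrey}), the oscillation of $|u|$ is at most $C\varepsilon_1^{1/2}$. As $\|u\|_2=1$, for small $\varepsilon_1$ we have $|u|\geq1/2$ everywhere. The section $\mathbf{e}=u/|u|$ then satisfies $\|\nabla\mathbf{e}\|_2\leq2\|\nabla u\|_2\leq2\varepsilon_1^{1/2}\leq1$.
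\end{proof}

\vspace{0.5cm}
\section{Bounds on the heat flow of a circle bundle}\label{heat}

The goal of this section is the following recurrence property.

\begin{prop}\label{recurrence}
Given $D,\Lambda,\varepsilon>0$, there are an integer $K$ and a number $\delta_0>0$ with the following property. Let $E$ be a bundle of rank two and $L$ a line bundle over $(X,g)\in\M(D)$, and suppose that
\begin{equation*}
\curv(L)\leq\delta_0,\qquad\lambda(E\otimes L^k)\leq\Lambda\ \text{ for all }0\leq k<K.
\end{equation*}
Then $\lambda(L^k)\leq\varepsilon$ for some $0<k<K$.
\end{prop}

\begin{remark}
Nothing is assumed about the curvature of $E$. To see what the hypothesis excludes, take a flat product torus with a factor of very small length $\ell$, and a flat $L$ with holonomy $e^{i\ell}$ around that factor and trivial holonomy around the others. Then $\lambda(L^k)=k^2$ for $k\leq\pi/\ell$, so no bounded power of $L$ is close to trivial.
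\end{remark}

Let $p^k_t(z,z')$ be the heat kernel of $L^k$, regarded as a function on $P\times P$ of weight $k$ in $z$ and $-k$ in $z'$. It satisfies $|p_t^k|\leq C_1$ for $t\geq1/4$. In the same way, regard the heat kernel $q_t^k$ of $E\otimes L^k$ as a function on $P\times P$ with values in homomorphisms between fibers of $E$. For an integer $K\geq1$, to be chosen later, form the Fej\'er means
\begin{equation*}
\tilde p_t=\sum_{|k|<K}\Big(1-\frac{|k|}{K}\Big)p_t^k,\qquad \tilde q_t=\sum_{|k|<K}\Big(1-\frac{|k|}{K}\Big)q_t^k.
\end{equation*}

\begin{lemma}\label{concentrated}
We have $\tilde p_t\geq0$. If $\lambda(E\otimes L^k)\leq\Lambda$ for $0\leq k<K$, there is $z_0\in P$ such that
\begin{equation*}
\int_P\tilde p_1(\cdot,z_0)^2\geq e^{-2\Lambda}K/6.
\end{equation*}
\end{lemma}
\begin{proof}
For $\nu>0$, the operator $\Delta+\nu T^2$ is the Laplacian of the connection metric on $P$ whose fibers have length $2\pi\nu^{-1/2}$. Its heat kernel is $\sum_ke^{-\nu k^2t}p_t^k$. The heat kernel of the pullback of $E$ is $\sum_ke^{-\nu k^2t}q_t^k$, and by the domination theorem on $P$ its operator norm is at most the former kernel. This inequality is preserved when we convolve both sides along the fibers with the Fej\'er kernel, which is nonnegative. The sums are then finite, and letting $\nu\to0$ we get $|\tilde q_t|_{\mathrm{op}}\leq\tilde p_t$.

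Since $E$ has rank two, Parseval's identity gives
\begin{equation*}
2\int_{P\times P}\tilde p_1^{\,2}\geq\int_{P\times P}|\tilde q_1|_{\mathrm{HS}}^2=\sum_{|k|<K}\Big(1-\frac{|k|}{K}\Big)^2\,\mathrm{Tr}\big(e^{-2\nabla^*\nabla}\text{ on }E\otimes L^k\big).
\end{equation*}
The terms with $k\geq0$ contribute at least $e^{-2\Lambda}K/3$, and the claim follows.
\end{proof}

Given $z_0\in P$, consider the positive solution of the horizontal heat equation $\partial_tf=\Delta f$ defined by
\begin{equation*}
f_t=\tfrac12\big(1+\tilde p_t(\cdot,z_0)\big).
\end{equation*}
For $t\geq1/2$ it satisfies
\begin{equation}\label{fbounds}
\int_Pf_t=1,\qquad\tfrac12\leq f_t\leq C_1K,\qquad|Tf_t|\leq C_1K^2.
\end{equation}
Its Fisher information is $I(t)=\int_P|\nabla f_t|^2/f_t$. The next lemma is an integrated form of the Li--Yau inequality \cite{LY}, proved by the method of Bakry and \'Emery \cite{BE}. We use the integrated form because it tolerates a curvature which is small only in $L^2$.

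\begin{lemma}\label{fisher}
There is $\varepsilon_2=\varepsilon_2(D)>0$ such that, if $K^4\curv(L)\leq\varepsilon_2$, then $I(t)\leq25$ for all $t\geq1$.
\end{lemma}
\begin{proof}
Take $\varepsilon_2\leq\varepsilon_0$, and let $t\geq1/2$ and $|k|<K$. The section $u=p_t^k(\cdot,z_0)$ is obtained by applying $e^{(t-1/4)\Delta}$ to a section bounded by $C_1$. By the spectral theorem, $\|u\|_2$, $\|\nabla u\|_2$ and $\|\Delta u\|_2$ are at most $C$, so $\|\nabla u\|_4\leq C$ by Lemma \ref{l4}. Summing over $k$, we get $\|\nabla f\|_4\leq CK$ and $\|\nabla Tf\|_4\leq CK^2$. By (\ref{fbounds}), the function $h=\log f$ then satisfies
\begin{equation}\label{hbounds}
\|Th\|_\infty\leq CK^2,\qquad\|\nabla Th\|_4\leq CK^3.
\end{equation}

We have $\partial_th=\Delta h+|\nabla h|^2$. Differentiating $I=\int f|\nabla h|^2$, integrating by parts and then using (\ref{bochner}), we find
\begin{align*}
I'&=-2\int_Pf\left(\tfrac12\Delta|\nabla h|^2-\langle\nabla h,\nabla\Delta h\rangle\right)\\
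&=-2\int_P\Big(f|\nabla\nabla h|^2+f\,\Ric(\nabla h,\nabla h)+2\,\omega(\nabla Th,\nabla f)-(Th)\langle d^*\omega,\nabla f\rangle\Big).
\end{align*}
By H\"older's inequality and (\ref{hbounds}), the last two terms contribute at most $CK^4\curv(L)$, which is at most $1$ if $\varepsilon_2$ is small. For the first term, since $\int f=1$ and $\int f\Delta h=-I$,
\begin{equation*}
\int_Pf|\nabla\nabla h|^2\geq\frac14\int_Pf(\Delta h)^2\geq\frac14I^2.
\end{equation*}
Hence $I'\leq-I^2/2+6I+1$ for $t\geq1/2$. In particular $I'\leq-I^2/4$ whenever $I\geq25$. If $I(t)>25$ for some $t\geq1$, then $I>25$ on all of $[1/2,t]$, and $(1/I)'\geq1/4$ on that interval. This gives $I(t)\leq8$, a contradiction.
\end{proof}

The last ingredient is a quantitative form of Wiener's observation that the Fourier coefficients of a measure with atoms do not decay. It is important that the conclusion does not depend on $M$.

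\begin{lemma}\label{wiener}
Given $m>0$ and $M\geq1$, there is $K_0=K_0(m,M,C_1)$ such that the following holds for $K\geq K_0$. Let $\varphi\geq0$ be a smooth function on $\mathbb{R}/2\pi\Z$ with
\begin{equation*}
\hat\varphi(0)\leq C_1,\qquad|\varphi'|\leq C_1K^2,\qquad\frac1{2\pi}\int_{\{\varphi\geq K/M\}}\varphi\,d\theta\geq m.
\end{equation*}
Then $|\hat\varphi(k)|\geq m/4$ for some $k\neq0$.
\end{lemma}
\begin{proof}
Put $Z=\{\varphi\geq K/M\}$ and $r=1/(2MC_1K)$. On the arc of radius $r$ about a point of $Z$ we have $\varphi\geq K/2M$, so this arc contributes at least $1/(4\pi M^2C_1)$ to $\hat\varphi(0)$. Hence a maximal $2r$-separated subset $\{\theta_1,\dots,\theta_n\}$ of $Z$ has $n\leq n_0:=4\pi M^2C_1^2$ elements. Every point of $Z$ is within $2r\leq1/K$ of some $\theta_i$.

Fix an integer $J\geq4C_1/m$, and put $K_0=4J(26J)^{n_0}$. By Dirichlet's theorem there is an integer $1\leq l\leq(26J)^{n_0}$ such that each $l\theta_i$ is within $1/4J$ of $2\pi\Z$. Then $l\theta$ is within $1/2J$ of $2\pi\Z$ for all $\theta\in Z$. The function $\psi(\theta)=J^{-1}\sum_{j=0}^{J-1}e^{ijl\theta}$ thus satisfies $|\psi|^2\geq\cos^2(1/2)\geq1/2$ on $Z$, and
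\begin{equation*}
\frac m2\leq\frac1{2\pi}\int|\psi|^2\varphi\,d\theta\leq\frac1{J^2}\sum_{j,j'=0}^{J-1}\big|\hat\varphi\big((j-j')l\big)\big|\leq\frac{C_1}{J}+\max_{k\neq0}|\hat\varphi(k)|.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{recurrence}]
We choose the constants in the following order:
\begin{equation*}
c=\frac{e^{-2\Lambda}}{24},\qquad m=\frac{c}{4C_1},\qquad t_1=1+\frac1\varepsilon\log\frac{4C_1}{m},\qquad M=\frac2c\,e^{25t_1/m},
\end{equation*}
then an integer $K\geq K_0(m,M,C_1)$, and finally $\delta_0=\varepsilon_2K^{-4}$.

Take $z_0$ as in Lemma \ref{concentrated}, so that $\int f_1^2\geq cK$. Put $a=K/M$ and $b=cK/2$; thus $\log(b/a)=25t_1/m$. By (\ref{fbounds}) we have $f_1^2\leq bf_1+C_1K(f_1-b)_+$, and integrating we obtain $\int(f_1-b)_+\geq2m$.

Let $\Theta$ be the convex function on $[0,\infty)$ which vanishes on $[0,a]$ and has derivative $\log(x/a)/\log(b/a)$ on $[a,b]$ and $1$ on $[b,\infty)$. Then $(x-b)_+\leq\Theta(x)\leq x$ and $x\Theta''(x)\leq m/25t_1$. By Lemma \ref{fisher}, for $t\geq1$,
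\begin{equation*}
\frac{d}{dt}\int_P\Theta(f_t)=-\int_P\Theta''(f_t)|\nabla f_t|^2\geq-\frac{m}{25t_1}I(t)\geq-\frac m{t_1}.
\end{equation*}
It follows that
\begin{equation*}
\int_{\{f_{t_1}\geq K/M\}}f_{t_1}\geq\int_P\Theta(f_{t_1})\geq\int_P\Theta(f_1)-m\geq m.
\end{equation*}
So the restriction $\varphi$ of $f_{t_1}$ to some fiber satisfies the third hypothesis of Lemma \ref{wiener}. The first two hold by (\ref{heatbound}) and (\ref{fbounds}). Since $\varphi$ is a trigonometric polynomial of degree less than $K$, we obtain $0<|k|<K$ and $z\in P$ with $|p^k_{t_1}(z,z_0)|\geq m/4$.

On the other hand, $p_{t_1}^k(z,z_0)$ is the inner product of $e^{(t_1-1)\Delta}p^k_{1/2}(\cdot,z_0)$ with $p^k_{1/2}(\cdot,z)$, and $\|p^k_{1/2}(\cdot,z')\|_2^2=p_1^k(z',z')\leq C_1$ for all $z'$. Therefore
\begin{equation*}
\frac m4\leq C_1e^{-(t_1-1)\lambda(L^k)},
\end{equation*}
which says that $\lambda(L^k)\leq\varepsilon$. As $\lambda(L^{-k})=\lambda(L^k)$, we may take $k>0$.
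\end{proof}

\vspace{0.5cm}
\section{The spectral gap}\label{gap}

We now prove a stronger form of Theorem \ref{gapthm}. For a class $\alpha\in\Gamma$, we write $\|\alpha\|_2$ for the norm of its harmonic representative, taken as always in the normalized measure.

\begin{thm}\label{gapfull}
For all $D,\Lambda>0$ there are $\delta,N>0$ with the following property. Suppose that $(X,g)\in\M(D)$ has a spin$^c$ structure $\spin$ with $\ind(\spin)>0$ and a spin$^c$ connection $A$ with $|\Rc_A|\leq\Lambda$. Then:
\begin{enumerate}
\item $\lambda_1^*(X,g)\geq\delta$;
\item $\|\alpha\|_2\geq\delta$ for every non-zero $\alpha\in\Gamma$;
\item if $b_1(X)=0$, then $|H_1(X;\Z)|\leq N$.
\end{enumerate}
\end{thm}
\begin{proof}
In this proof, constants may also depend on $\Lambda$. Let $K$ and $\delta_0$ be given by Proposition \ref{recurrence} for the parameters $D$, $7+2\Lambda$ and $\varepsilon_1$. We claim that, after decreasing $\delta_0$, the following holds.
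\begin{itemize}
\item[$(*)$] If $\curv(L)\leq\delta_0$ and $\ind(\spin\otimes L^k)>0$ for all $k\geq0$, then for some $0<k<K$ the bundle $L^k$ has a section $\mathbf{e}$ of unit length with $\|\nabla\mathbf{e}\|_2\leq1$.
\end{itemize}
Indeed, for each $0\leq k<K$ there is a harmonic spinor $\phi\in\Gamma(S^+\otimes L^k)$ with $\|\phi\|_2=1$. The curvature term of the twisted connection is $\Rc_A+k\rho(i\omega^+)$. So (\ref{weitz}) and (\ref{sobolev}) give, for small $\delta_0$,
\begin{equation*}
\|\nabla\phi\|_2^2\leq3+\Lambda+CK\delta_0\|\phi\|_4^2\leq3+\Lambda+\tfrac12\left(\|\nabla\phi\|_2^2+1\right).
\end{equation*}
Thus $\lambda(S^+\otimes L^k)\leq7+2\Lambda$, and Proposition \ref{recurrence} provides $0<k<K$ with $\lambda(L^k)\leq\varepsilon_1$. We may assume $K\delta_0\leq\varepsilon_1$, and then $(*)$ follows from Proposition \ref{trivial}.

(1) Let $a$ be a real coexact eigenform with eigenvalue $\lambda\leq1$ and $\|a\|_2=2$. Lemma \ref{weyl}, applied to $\nabla^*\nabla+\Ric$, gives $\|a\|_\infty\leq C$. The trivial bundle $L$ with connection $d+ia$ has $\omega=da$ and $d^*\omega=\lambda a$, so $\curv(L)\leq C\sqrt\lambda$. If this were at most $\delta_0$, then $(*)$ would give $k\geq1$ and a map $\mathbf{e}:X\to S^1$ with
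\begin{equation*}
\|\mathbf{e}^{-1}d\mathbf{e}+ika\|_2\leq1.
\end{equation*}
But $\mathbf{e}^{-1}d\mathbf{e}$ is closed, hence orthogonal to $a$, so the left hand side is at least $2$. Therefore $C\sqrt\lambda>\delta_0$.

(2) Suppose $\|\alpha\|_2<\delta$. The integer $\alpha^2$ has absolute value at most $\vol(X)\delta^2$, so it vanishes if $\delta$ is small. Replacing $\alpha$ by $-\alpha$ if necessary, assume $\alpha\cdot c_1(\spin)\geq0$. Let $L$ be a line bundle with harmonic curvature whose Chern class represents $\alpha$. Then $\curv(L)=2\pi\|\alpha\|_2$, and
\begin{equation*}
\ind(\spin\otimes L^k)=\ind(\spin)+\tfrac k2\,\alpha\cdot c_1(\spin)>0\qquad\text{for }k\geq0.
\end{equation*}
If $2\pi\delta\leq\delta_0$, then $(*)$ shows that a positive power of $L$ is trivial, so $\alpha=0$.

(3) When $b_1=0$, the Chern class identifies the characters of $H_1=H_1(X;\Z)$ with the torsion of $H^2(X;\Z)$. Applying $(*)$ to flat line bundles, we see that every character has order less than $K$. It remains to bound the number of generators of $H_1$.

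Let $\hat X$ be the cover with deck group $H_1$. The lifted Dirac operator has index at least $|H_1|$. By (\ref{weitz}), the operator $\nabla^*\nabla$ on the lift of $S^+$ has at least $|H_1|$ eigenvalues not exceeding $3+\Lambda$. By domination, the trace of the scalar heat operator of $\hat X$ at time one is at least $e^{-3-\Lambda}|H_1|/2$. So the unnormalized heat kernel of $\hat X$ is at least $1/(C\vol(X))$ at some point $(x,x)$. The Li--Yau bound recalled in Section \ref{analysis} gives $\vol B(x,1)\leq C\vol(X)$, and then $\vol B(x,4D)\leq C\vol(X)$ by Bishop--Gromov. The deck transformations which move $x$ by at most $2D$ generate $H_1$. They carry the open Dirichlet domain of $x$ to disjoint subsets of $B(x,4D)$, each of volume $\vol(X)$, so there are at most $C$ of them.
\end{proof}

\begin{remark}
The hypothesis on the index is necessary. The products of a circle with the Heisenberg nilmanifolds are spin and have signature zero. They carry almost flat metrics with arbitrarily small $\lambda_1^*$, and the torsion in their first homology is unbounded.
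\end{remark}

\vspace{0.5cm}
\section{Geometric bounds on the count of solutions}\label{count}

In this section we prove the following.

\begin{prop}\label{swbound}
If $(X,g)\in\M(D)$ is admissible, then $|\SW(X,\spin)|\leq C$ for all $\spin$.
\end{prop}

We may assume $\SW(X,\spin)\neq0$, and we use the notation of (\ref{reduced}). By (\ref{pointwise}), Theorem \ref{gapfull} applies with $\Lambda=7$. For $\xi\in\Gamma(\mathfrak{h})$, the form $a=G\xi$ satisfies $d^*da=2d^*d^+a=d^*\zeta$, where $\zeta=2\rho^{-1}\xi$. Hence $\|da\|_2\leq\|\zeta\|_2$, and the spectral gap gives $\|a\|_2\leq C\|\xi\|_2$. By Lemma \ref{moser},
\begin{equation}\label{green}
\|G\xi\|_\infty\leq C\|\xi\|_\infty.
\end{equation}
By density this holds for all continuous $\xi$.

The pointwise bound (\ref{pointwise}) would be lost in a finite-dimensional approximation, so we first build it into the equations. For a smooth function $\beta:[0,\infty)\to\mathbb{R}$ and $\Psi\in L^8_1(S^+)$, put
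\begin{equation*}
q_\beta(\Psi)=\beta(|\Psi|^2)\,q(\Psi),\qquad c_\beta(\Psi)=\rho\big(G(q_\beta(\Psi)-\xi_0)\big)\Psi,\qquad h_\beta(\Psi)=\Pi(q_\beta(\Psi)-\xi_0).
\end{equation*}
We always have $h_\beta(0)=-\Pi\xi_0\neq0$, so none of the maps considered below vanishes at the origin.

Fix a smooth nondecreasing function $\gamma$ with $\gamma(x)=x/2$ for $x\leq10$ and $\gamma(x)=6$ for $x\geq14$. We say that $\beta$ is \textit{adapted} to $\Psi$ if
\begin{equation*}
\left|\tfrac12x\beta(x)-\gamma(x)\right|\leq\tfrac12\qquad\text{for }0\leq x\leq\|\Psi\|_\infty^2.
\end{equation*}
For example, $\beta_0(x)=2\gamma(x)/x$ is adapted to every $\Psi$. If $\beta$ is adapted to $\Psi$, then pointwise
\begin{equation}\label{adapted}
|q_\beta(\Psi)|\leq10,\qquad\langle q_\beta(\Psi)\Psi,\Psi\rangle\geq5|\Psi|^2-77,\qquad|G(q_\beta(\Psi)-\xi_0)|\leq C_2,
\end{equation}
where the last bound comes from (\ref{green}), and $C_2=C_2(D)$ is now fixed.

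\begin{lemma}\label{apriori}
There is $R=R(D)$ with the following property. Let $\Phi,\Psi\in L^8_1(S^+)$, let $\beta$ be adapted to $\Psi$, and suppose that
\begin{equation*}
\Dir\Phi+c_\beta(\Psi)=0,\qquad h_\beta(\Psi)=0,\qquad\|\Phi-\Psi\|_2\leq1.
\end{equation*}
Then $\|\Psi\|_2<R$.
\end{lemma}
\begin{proof}
Put $a=G(q_\beta(\Psi)-\xi_0)$, $A=A_0+a$ and $r=\|\Psi\|_2$. The two equations say that $\Dir_A\Phi=\rho(a)(\Phi-\Psi)$ and $\Rc_A=q_\beta(\Psi)+\eta$. By (\ref{weitz}) and (\ref{adapted}),
\begin{align*}
C_2^2\geq\|\Dir_A\Phi\|_2^2&\geq-4\|\Phi\|_2^2+\int\langle q_\beta(\Psi)\Phi,\Phi\rangle\\
&\geq-4(r+1)^2+(5r^2-77)-10(2r+1).
\end{align*}
The last expression is a monic quadratic polynomial in $r$, so $r$ is bounded in terms of $C_2$.
\end{proof}

Put $\mu=C_2(R+1)$. Let $U$ and $U'$ be the sums of the eigenspaces of $\Dir^*\Dir$ and $\Dir\Dir^*$ with eigenvalue at most $\mu^2$, and let $\pi$ and $\pi'$ be the orthogonal projections onto them. The operator $\Dir$ maps $U$ to $U'$. It maps $\ker\pi$ isomorphically onto $\ker\pi'$, and $\|\Dir w\|_2\geq\mu\|w\|_2$ for $w\in\ker\pi$. By (\ref{weitz}), (\ref{pointwise}) and Lemma \ref{weyl},
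\begin{equation}\label{ubounds}
\dim U\leq C,\qquad\|v\|_\infty\leq C\|v\|_2\ \text{ for }v\in U.
\end{equation}
Let $B\subset U$ be the open $L^2$ ball of radius $R$, and define
\begin{equation*}
F_\beta:U\to U'\oplus H,\qquad F_\beta(v)=\big(\Dir v+\pi'c_\beta(v),\ h_\beta(v)\big).
\end{equation*}

\begin{lemma}\label{model}
If $\beta$ is adapted to every $v\in\bar B$, then $F_\beta$ has no zero on $\partial B$, and $\SW(X,\spin)=\pm\#(F_\beta,B)$.
\end{lemma}
\begin{proof}
Suppose that $v\in\bar B$ and $F_\beta(v)=0$. Let $w\in\ker\pi$ solve $\Dir w=-(1-\pi')c_\beta(v)$. Then $\|w\|_2\leq C_2R/\mu\leq1$, and Lemma \ref{apriori} with $\Phi=v+w$ and $\Psi=v$ shows that $v\in B$. This proves the first claim. The functions $\beta$ in question form a convex set, so it is enough to prove the second claim for $\beta_0$. We use three homotopies, each with parameter $\tau\in[0,1]$.

First consider $\Phi\mapsto(\Dir\Phi+c_\beta(\Phi),h_\beta(\Phi))$ with $\beta=(1-\tau)+\tau\beta_0$. For $\tau=0$ this is the map $\mathcal{F}$ of (\ref{reduced}). Its zeros are smooth, and solve (\ref{sweq}) with $q_\beta$ in place of $q$. Since $x\beta(x)/2>4$ for $x>8$, the maximum principle again gives $|\Phi|^2\leq8$, and $\beta=1$ in that range. So the zero set does not depend on $\tau$. By Lemma \ref{apriori} with $\Psi=\Phi$, it is contained in $\mathcal{O}=\{\Phi:\|\pi\Phi\|_2<R\}$.

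Next consider
\begin{equation*}
\Phi\mapsto\big(\Dir\Phi+c_{\beta_0}(\Psi),\ h_{\beta_0}(\Psi)\big),\qquad\text{where }\Psi=\pi\Phi+(1-\tau)(1-\pi)\Phi.
\end{equation*}
Let $\Phi\in\bar{\mathcal{O}}$ be a zero, and put $x=\|(1-\pi)\Phi\|_2$. Then $\mu x\leq\|\Dir\Phi\|_2\leq C_2(R+x)$, so $x\leq1$. Lemma \ref{apriori} gives $\|\pi\Phi\|_2\leq\|\Psi\|_2<R$, so there are no zeros on $\partial\mathcal{O}$. The total zero set is also compact. Indeed, by (\ref{adapted}) and the elliptic estimate for $\Dir$, the zeros satisfy $\|\Phi\|_{L^8_1}\leq C'\|\Phi\|_8$, where $C'$ may depend on $g$ and $A_0$. Being bounded in $L^2$, they are bounded in $L^8_1$ by interpolation. They are therefore precompact in $C^0$, and then in $L^8_1$ by the equation.

Finally consider
\begin{equation*}
\Phi\mapsto\big(\Dir\Phi+\pi'c_{\beta_0}(\pi\Phi)+(1-\tau)(1-\pi')c_{\beta_0}(\pi\Phi),\ h_{\beta_0}(\pi\Phi)\big).
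\end{equation*}
Its zeros are the sums $v+w$, where $F_{\beta_0}(v)=0$ and $w\in\ker\pi$ is determined continuously by $v$ and $\tau$. So its total zero set in $\mathcal{O}\times[0,1]$ is compact. For $\tau=1$ this map is the product of $F_{\beta_0}$ with the isomorphism $\Dir:\ker\pi\to\ker\pi'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{swbound}]
By (\ref{ubounds}), the elements of $\bar B$ are bounded pointwise by a constant depending only on $D$. By the Weierstrass theorem there is a \textit{polynomial} $\beta$, depending only on $D$, which is adapted to all of them. Then $F_\beta$ is a polynomial map of degree at most $e=2\deg\beta+3$ in $n=2\dim_{\mathbb{C}}U\leq C$ real variables.

As $\SW(X,\spin)\neq0$, the number $j=d(\spin)/2$ is a nonnegative integer. Adding a summand $\mathbb{C}^j$ to the target cuts the quotient of the zero set down by the $j$-th power of the Chern class. So, by Lemma \ref{model}, $\SW(X,\spin)=\pm\#(F',B)$, where
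\begin{equation*}
F':U\to U'\oplus\mathbb{C}^j\oplus H,\qquad F'(v)=F_\beta(v)+(\ell v,y),
\end{equation*}
for any sufficiently small complex linear map $\ell:U\to U'\oplus\mathbb{C}^j$ and vector $y\in H$. For such $(\ell,y)$ there are no zeros on $\partial B$ or at the origin. For $v\neq0$ the map $(\ell,y)\mapsto(\ell v,y)$ is onto, so by Sard's theorem we can arrange that $F'$ is transverse to zero on $B$. Its zero set in $B$ is then a finite union of circle orbits, and $\#(F',B)$ counts these with signs. Each of them is a connected component of the real algebraic set $F'^{-1}(0)$. By Milnor's theorem \cite{Mil}, a subset of $\mathbb{R}^n$ defined by polynomial equations of degree at most $e$ has at most $e(2e-1)^{n-1}$ components.
\end{proof}

\vspace{0.5cm}
\section{The basic classes and end of the proof}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{boundthm}]
Choose a metric with $(X,g)\in\M(D)$, a spin$^c$ structure with $\SW(X,\spin)\neq0$, and a solution $(A,\Phi)$ of (\ref{sweq}). By (\ref{weitz}), (\ref{pointwise}) and Lemma \ref{weyl}, we have $\ind(\spin)\leq\dim\ker\Dir_A\leq C$. Since $d(\spin)\geq0$, formula (\ref{dimension}) bounds $b^+$. The bound on $|H_1|$ is part (3) of Theorem \ref{gapfull}, and the bound on the invariants is Proposition \ref{swbound}.
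\end{proof}

For the finiteness theorem we need a standard fact about integral lattices.

\begin{lemma}\label{lattice}
Let $\Gamma_0$ be a possibly degenerate lattice. Up to isometry, it has only finitely many primitive embeddings into unimodular lattices $\Gamma$ of a given rank.
\end{lemma}
\begin{proof}
Write $\Gamma_0=I\oplus\Gamma_1$, where $I$ is the radical, and let $e_i$ be a basis of $I$. The map $\Gamma\to\mathrm{Hom}(\Gamma_0,\Z)$ is onto, so there are $f_i\in\Gamma$ orthogonal to $\Gamma_1$ with $f_i\cdot e_j=\delta_{ij}$. Adding elements of $I$ to them, we can arrange that $f_i\cdot f_j=0$ for $i\neq j$ and $f_i^2\in\{0,1\}$. There are thus finitely many possibilities for the nondegenerate lattice $\Gamma_2$ spanned by $\Gamma_0$ and the $f_i$. The determinant of $\Gamma_2^\perp$ divides that of $\Gamma_2$, and there are finitely many lattices of given rank and non-zero determinant \cite[Chapter 9]{Cas2}. Finally, $\Gamma$ lies between $\Gamma_2\oplus\Gamma_2^\perp$ and its dual.
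\end{proof}

\begin{proof}[Proof of Theorem \ref{finitethm}]
In this proof, constants depend on $D$ and $b$. Choose a metric with $(X,g)\in\M(D)$. The rank of $\Gamma$ is bounded by Theorem \ref{boundthm}. For $\alpha\in H^2(X;\mathbb{R})$, let $\alpha^\pm$ be the self-dual and anti-self-dual parts of its harmonic representative. Define a Euclidean norm by
\begin{equation*}
|\alpha|_*^2=\|\alpha^+\|_2^2+\vol(X)\|\alpha^-\|_2^2.
\end{equation*}
Since $\alpha^2=\vol(X)(\|\alpha^+\|_2^2-\|\alpha^-\|_2^2)$ and $\vol(X)\leq C$, we have
\begin{equation}\label{majorant}
|\alpha\cdot\alpha'|\leq C|\alpha|_*|\alpha'|_*.
\end{equation}

The lattice $\Gamma$ has no short vectors in this norm. Indeed, if $\alpha\in\Gamma$ and $|\alpha|_*$ is small, then $\alpha^2=0$ by (\ref{majorant}). In that case $\|\alpha\|_2^2=2\|\alpha^+\|_2^2\leq2|\alpha|_*^2$, and $\alpha=0$ by part (2) of Theorem \ref{gapfull}.

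Now let $\kappa=c_1(\spin)$ be a basic class, that is, suppose $\SW(X,\spin)\neq0$. For a solution $(A,\Phi)$, the form $\kappa^+$ is the harmonic projection of $\frac{i}{2\pi}F^+_{A^t}$, so $\|\kappa^+\|_2\leq C$ by (\ref{pointwise}). Moreover $\kappa^2\geq-b$ by (\ref{dimension}). It follows that $|\kappa|_*\leq C$.

Let $\Gamma_0$ be the intersection of $\Gamma$ with the real span of the basic classes. It has a maximal linearly independent subset of bounded norm, and hence a basis of bounded norm \cite[Chapter V]{Cas1}. By (\ref{majorant}), the intersection matrix in this basis is bounded. Since there are no short vectors, Minkowski's theorem bounds the covolume of $\Gamma_0$ from below. By Cramer's rule, the coordinates of the basic classes in this basis are bounded.

At most $|H_1(X;\Z)|$ spin$^c$ structures have a given Chern class in $\Gamma$. So by Theorem \ref{boundthm} the function in the definition of the Seiberg--Witten type takes bounded values. This function is supported on basic classes, and therefore there are finitely many possibilities for it and for the lattice $\Gamma_0$. Lemma \ref{lattice} completes the proof.
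\end{proof}

Corollary \ref{exotic} follows, because $b^-$ is fixed and at most one of the $X_i$ has vanishing invariants.

\begin{proof}[Proof of Corollary \ref{surfaces}]
(1) By theorems of Taubes \cite{Tau1}, \cite{Tau2}, the canonical class of such a manifold is basic and has nonnegative square. This square equals $4+5b^+-b^-$. So $b^-\leq4+5N(D)$ by Theorem \ref{boundthm}, and Theorem \ref{finitethm} applies.

(2) A simply connected minimal surface is rational, $K3$, properly elliptic or of general type \cite{BHPV}. The first two classes contain finitely many diffeomorphism types. If a surface in one of the other two is admissible, its canonical class is basic \cite{Wit}, \cite{FM}. So in all cases $b^+\leq\max(1,N(D))$.

For surfaces of general type this bounds the holomorphic Euler characteristic, and hence both Chern numbers by the Bogomolov--Miyaoka--Yau inequality. There are finitely many deformation types of such surfaces with given Chern numbers \cite[Chapter VII]{BHPV}.

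A simply connected minimal properly elliptic surface is diffeomorphic to $E(n)_{p,q}$, where $n\geq1$, the integers $p,q\geq1$ are coprime, and $p,q\geq2$ if $n=1$ \cite[Chapter 3]{GS}. It has $b^+=2n-1$ and $b^-=10n-1$, so it is admissible, and both $n$ and $b^-$ are bounded. Its canonical class is $npq-p-q$ times a primitive class. By Theorem \ref{finitethm} this number is bounded, and therefore so are $p$ and $q$.
\end{proof}

\vspace{0.5cm}

\end{document}
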